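# The chiral central charge of invertible lattice states, and the periodic table under interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the chiral central charge $c$ of an arbitrary two-dimensional invertible state of lattice fermions. It is real valued, additive, invariant under all locality-preserving automorphisms, and equal to half the Chern number for free fermions. It is defined by the edge energy current at temperature $T$, which we prove equals $\frac{\pi}{12}cT^2+O(T^\infty)$ for every boundary condition. No clustering or uniqueness of Gibbs states is assumed. It follows that the $p+ip$ superconductor has infinite order among interacting phases; its Chern number was previously known to be stable only modulo 48. We also prove stability of the $\mathbb Z_2$ index of two-dimensional class DIII and of the strong Fu–Kane–Mele index in three dimensions. In particular, the whole two-dimensional column of the periodic table survives interactions.

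## 1. Introduction

### 1.1 The problem and previous results

Which phases in the periodic table of free fermions [Ki09] remain distinct when arbitrary interactions are allowed? In two dimensions the table has five nonzero entries. Classes A and C are protected by a Hall conductance [HM, KSo]. Bachmann, Bols and Rahnama [BBR] settled class AII. This leaves D and DIII.

Class D is the basic case, since it has no symmetry. It is expected to be protected by the chiral central charge, but defining this number as an invariant of lattice states has been an open problem; see [So24, Ku]. The best previous results are the following.

- Kitaev [Ki06, App. D] and Kapustin and Spodyneiko [KSp20] define it by thermal transport, under unproved assumptions on the Gibbs states.
- The modular commutator [KSKA] is a proposed formula, but it can take spurious values on trivial states [GL].
- Sopenko [So24] constructed a torsion-valued index, for a coarser equivalence relation than ours. He proved that free states with Chern number $\nu\not\equiv0\pmod{48}$ are nontrivial. His refined index for bosons [So25] is conjectured to capture $c$.
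- Jones, Sopenko and Thorngren [JST] work with infinite-dimensional sites and strict locality. They prove nontriviality of the Majorana and $E_8$ phases in that setting, and announce an extension to other conformal nets.

For class DIII in two dimensions and class AII in three, there are well-known physical arguments for stability [QHRZ, RF]. I know of no earlier proofs.

### 1.2 Setting

Let $\mathcal A$ be the CAR algebra over $\ell^2(\mathbb Z^d;\mathbb C^n)$, with $d=2$ until Section 6. It has a parity automorphism $\theta$, a unique tracial state $\operatorname{tr}$, a Fock vacuum $\omega_0$, and on-site number operators $n_x$. Tensor products are graded. Balls $B_r(x)$ refer to the sup norm. The letter $F$ denotes a nonincreasing function that decays faster than every power and may change from line to line.

A family $(A_x)$ is *local* if it is uniformly bounded and $\operatorname{dist}(A_x,\mathcal A_{B_r(x)})\le F(r)$. An *interaction* is a local family of even self-adjoint operators. For interactions $A,A'$ we have $\|[A_x,A'_y]\|\le F(|x-y|)$. Moreover, $\sum_y w_{xy}[A_x,A'_y]$ is a local family whenever $|w_{xy}|\le1+|x-y|$.

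An automorphism $\alpha$ is *locality preserving* if it commutes with $\theta$ and $\alpha^{\pm1}$ map local families to local families. Examples are quantum cellular automata and, by Lieb–Robinson bounds [NSY], the *locally generated automorphisms* (LGAs). The latter are the finite-time evolutions of time-dependent interactions, which define phases in [BBR].

An even pure state $\omega$ is *invertible* if $\omega\otimes\omega'=\omega_0\circ\alpha$ for some even state $\omega'$ of a second system and some locality-preserving $\alpha$. Every even pure product state is the image of $\omega_0$ under an on-site automorphism.

**Definition.** An interaction $g$ is *null* for $\omega$ if $g_x\ge0$ and $\omega(g_x)=0$ for all $x$. A null interaction $h$ is a *parent* of $\omega$ if every null interaction $g$ satisfies
$$g_x\le\sum_yF(|x-y|)\,h_y\qquad\text{for some }F .$$

A parent is thus a frustration-free Hamiltonian that detects every local deviation from $\omega$. Every invertible state has one (Lemma 2).

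Free states are described by the Majorana field $\Phi(f)$, linear in $f\in\ell^2(\mathbb Z^2;\mathbb C^{2n})$, with $\Phi(f)^*=\Phi(\bar f)$ and $\{\Phi(f)^*,\Phi(g)\}=\langle f,g\rangle$. Let $P$ be a projection with $\bar P=1-P$ and $\|P_{xy}\|\le F(|x-y|)$. The operators $b^*(f)=\Phi(f)$, $f\in\operatorname{Ran}P$, are creation operators generating $\mathcal A$, and $\omega_P$ is their vacuum. The Chern number is the integer [ASS]
$$\nu(P)=2\pi i\operatorname{Tr}\,[P1_{x_1\le0}P,\;P1_{x_2>0}P].$$
It equals $\pm1$ for the $p+ip$ superconductor. Translation invariance is not assumed.

### 1.3 Results

For self-adjoint $K\in\mathcal A$, let $\varphi_K=\operatorname{tr}(e^{-K}\,\cdot\,)/\operatorname{tr}e^{-K}$. Let $h$ be a parent of $\omega$ and put $\Lambda_L=[-L,L]\times[1,2L]$. A *sample* is a sum $H=\sum_{x\in\Lambda_L}H_x$, where the interaction $(H_x)$ equals $h$ outside a boundary layer of fixed width. The boundary terms are arbitrary, with locality bounds uniform in $L$.

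The energy current from $x$ to $y$ is $i[H_x,H_y]$. The current along the lower edge at inverse temperature $\beta$ is therefore
$$I(\beta,H)=\sum_{\substack{x_1\le0<y_1\\ x_2,\,y_2\le4\beta}}\varphi_{\beta H}\big(i[H_x,H_y]\big).\tag{1}$$

**Theorem A.** *For every invertible state $\omega$ on $\mathbb Z^2$ there is a real number $c(\omega)$ such that, for every parent, every family of samples and every integer $p\ge1$,*
$$\Big|\beta^2I(\beta,H)-\frac{\pi}{12}\,c(\omega)\Big|\le C_p\,\beta^{-p}\qquad(\beta\ge2,\ L\ge\beta^{3p+12}).$$
*Moreover:*

1. *$c(\omega\circ\alpha)=c(\omega)$ for every locality-preserving $\alpha$.*
2. *$c(\omega_1\otimes\omega_2)=c(\omega_1)+c(\omega_2)$.*
3. *$c(\omega)=0$ if $\omega$ has a parent with commuting terms. This includes product states.*
4. *$\omega_P$ is invertible and $c(\omega_P)=\nu(P)/2$.*

So free states with different Chern numbers are never related by a locality-preserving automorphism, even after stacking with product states. A free state with $\nu\ne0$ has no commuting parent, even with rapidly decaying tails allowed.

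For the second theorem we impose an on-site antilinear time reversal $\tau$ with $\tau^2=\theta$, induced by a one-particle antiunitary $T$. This is class DIII. In class AII we also impose charge conservation. Following [BBR], an LGA is *symmetric* if its generating terms satisfy $\tau(G_x(t))=-G_x(t)$ and, in class AII, conserve charge. Two states are *stably equivalent* if a symmetric LGA relates them after stacking with symmetric pure product states.

**Theorem B.**

1. *In two dimensions, stably equivalent free states of class DIII have the same $\mathbb Z_2$ index.*
2. *In three dimensions, the charge $\mu(P)\in\mathbb R/\mathbb Z$ bound to a magnetic monopole, defined in (11), is the same for stably equivalent free states of class AII. For translation-invariant states it equals $\nu_0/2$, where $\nu_0\in\mathbb Z_2$ is the strong Fu–Kane–Mele index.*

The LGAs here may be strongly interacting and need not be translation invariant.

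**Corollary C.** *All five strong invariants in the two-dimensional column of the periodic table are invariants of interacting phases.*

I do not prove that $c$ is quantized on general interacting states, and I do not treat states with anyons.

**Idea of Theorem A.** We work on length scales polynomial in $\beta$. On those scales the bulk has essentially no thermal excitations, so the current is conserved along the edge. The main point is to show that the current is also *locally determined*, without knowing anything about correlations on the edge. This follows from a quantitative form of Bloch's variational argument; a one-dimensional energy version, assuming clustering, is in [KSp19]. Any two edges can be joined, so all edges carry the same current.

## 2. Parents

**Lemma 1.** *If $v$ is an interaction and $\omega_0(v_x^2)=0$, then $\pm v_x\le\sum_yF(|x-y|)n_y$, with $F$ depending only on the locality bounds of $v$. In particular, $(n_x)$ is a parent of $\omega_0$.*

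*Proof.* Let $\Pi_r$ project onto the vacuum of $B_r(x)$. Put $\Pi_{-1}=1$ and $D_r=\Pi_{r-1}-\Pi_r$. For $A\in\mathcal A_{B_r(x)}$ we have $\|A\Pi_r\|^2=\omega_0(A^*A)$. Approximating $v_x$ by such operators gives $\varepsilon_r:=\|v_x\Pi_{r-1}\|\le F(r)$.

Hence $v_x=\sum_{r,s\ge0}D_rv_xD_s$, with $\|D_rv_xD_s\|\le\sqrt{\varepsilon_r\varepsilon_s}$. By Cauchy–Schwarz,
$$\pm v_x\le\Big(\sum_s\sqrt{\varepsilon_s}\Big)\sum_r\sqrt{\varepsilon_r}\,D_r .$$
Now use $D_r\le\sum_{y\in B_r(x)}n_y$. For the last claim, a null term satisfies $g_x^2\le\|g_x\|g_x$, so $\omega_0(g_x^2)=0$. ∎

**Lemma 2.**

(a) *If $h$ is a parent of $\omega$ and $\alpha$ is locality preserving, then $\alpha^{-1}(h)$ is a parent of $\omega\circ\alpha$.*

(b) *Every invertible state has a parent.*

(c) *If $h^1,h^2$ are parents of invertible states $\omega_1,\omega_2$, then $h^1+h^2$ is a parent of $\omega_1\otimes\omega_2$.*

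(d) *$\omega_P$ is invertible, and $h_x=\sum_{j\text{ at }x}b^*(Pe_j)\,b(Pe_j)$ is a parent. Here $(e_j)$ is the standard basis.*

*Proof.* Part (a) is immediate.

(b) Let $\omega\otimes\omega'=\omega_0\circ\alpha$. Then $\tilde n=\alpha^{-1}(n)$ is a parent of $\omega\otimes\omega'$. The slice map $E'=\mathrm{id}\otimes\omega'$ is positive, fixes the first factor and preserves supports. So $h_x=E'(\tilde n_x)$ is null for $\omega$. If $g$ is null for $\omega$, apply $E'$ to $g_x\le\sum_yF(|x-y|)\tilde n_y$.

(c) Choose inverses $\omega_i'$, and $\tilde n^i$ as in (b). Then $\tilde n^1+\tilde n^2$ is a parent of the fourfold product, so it dominates every null interaction of $\omega_1\otimes\omega_2$. Slicing with $\omega_1'\otimes\omega_2'$ turns $\tilde n^i$ into a null interaction of $\omega_i$, which is in turn dominated by $h^i$.

(d) We use a standard rotation. The real antisymmetric operators $J_1=i(2P-1)\otimes\sigma_3$ and $J_0=1\otimes i\sigma_2$ square to $-1$ and anticommute. Hence
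$$e^{\frac\pi4J_1J_0}=(1+J_1J_0)/\sqrt2$$
conjugates $J_1$ to the on-site operator $J_0$. Thus $\omega_P\otimes\omega_{1-P}=\omega_0\circ\alpha$ for a locality-preserving Bogoliubov automorphism $\alpha$.

The parent built in (b) then consists, at $x$, of boundedly many terms $b^*(f)b(f)$, with $f\in\operatorname{Ran}P$ decaying rapidly away from $x$. These satisfy
$$b^*(f)b(f)\le\|f\|_1\sum_j|f_j|\,b^*(Pe_j)b(Pe_j).$$
So the null interaction $h$ dominates a parent and is itself one. ∎

## 3. The bulk is cold

From now on $\beta$ is large. A quantity is *negligible* if it is $O(\beta^{-k})$ for every $k$, and $\approx$ means equality up to a negligible error. Constants never depend on the number of terms in a Hamiltonian.

We use the Gibbs variational principle: among states $\chi=\operatorname{tr}(\rho\,\cdot\,)$, the state $\varphi_K$ minimizes $\chi(K)-S(\chi)$, where $S(\chi)=-\operatorname{tr}\rho\log\rho$.

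**Lemma 3.** *Let $h$ be a parent of $\omega_0$, and let $K=\beta\sum_xk_x$ be a finite sum, where $k$ is an interaction. Suppose that for all $x\in B_\beta(z)$,*
$$\omega_0(k_x^2)=0,\qquad k_x\ge h_x-\beta^{-1}\sum_yF(|x-y|)\,n_y .$$
*Then $\varphi_K(n_z)\approx0$.*

*Proof.* Write $\varphi=\varphi_K$, $B_r=B_r(z)$ and $N(r)=\sum_{x\in B_r}\varphi(n_x)$. Let $s=\lceil\sqrt\beta\,\rceil$ and $2s\le r\le\beta/2$. Let $E$ be the slice map that evaluates the vacuum on $B_r$. We claim that
$$\varphi(K-EK)\le\sqrt\beta\,N(r)+n|B_r|\,e^{-\sqrt\beta}.\tag{2}$$

By norm continuity we may assume, for this claim, that $K$ is supported in a finite box. We use ordinary von Neumann entropies there. The state $\varphi\circ E$ is the vacuum on $B_r$ times the restriction of $\varphi$ to the complement. The variational principle and subadditivity give
$$\varphi(K-EK)\le S(\varphi)-S(\varphi\circ E)\le S(\varphi|_{B_r}).$$
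The variational principle for $\sqrt\beta\sum_{x\in B_r}n_x$ bounds the last entropy by the right side of (2).

We now split the terms on the left of (2) into three groups.

- *Terms with $|x-z|>r+s$.* Here $\|k_x-Ek_x\|\le F(|x-z|-r)$, so their sum is negligible.
- *Terms with $|x-z|\le r-s$.* Here $\|Ek_x\|\approx0$, because $\omega_0(k_x)=0$. Sum the inequality $n_x\le\sum_yF(|x-y|)h_y$ over $B_{r-2s}$ and use the hypothesis. For some $c_0>0$ this gives
$$\sum_{x\in B_{r-s}}\varphi(k_x)\ge c_0N(r-2s)-C\beta^{-1}N(r)-O(\beta^{-\infty}).$$
- *The remaining terms.* By Lemma 1 and $En_y\le n_y$, both $\pm k_x$ and $\pm Ek_x$ are at most $\sum_yF(|x-y|)n_y$. The sum of $|\varphi(k_x-Ek_x)|$ over these terms is at most $C\,(N(r+2s)-N(r-2s))+O(\beta^{-\infty})$.

Dividing (2) by $\beta$, we obtain
$$c_0N(r-2s)\le C\big(N(r+2s)-N(r-2s)\big)+C\beta^{-1/2}N(r+2s)+O(\beta^{-\infty}).$$
Hence $N(r-2s)\le\eta\,N(r+2s)+O(\beta^{-\infty})$, with $\eta<1$ independent of $\beta$. This is the hole-filling inequality familiar from elliptic regularity. Iterate it $\lfloor\sqrt\beta/10\rfloor$ times, starting at $r=2s$, and use $N(\beta)\le C\beta^2$. The result is $N(0)\approx0$. ∎

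For $g\ge0$ and any state $\chi$, Cauchy–Schwarz gives
$$|\chi([g,X])|\le2\|X\|\,\big(\|g\|\,\chi(g)\big)^{1/2}.\tag{3}$$

Consider the *standard sample* $H=\sum_{x\in\Lambda_L}h_x$ of an invertible state. Stack it with the standard sample of an inverse and apply $\alpha$. Lemmas 1–3 then give $\varphi_{\beta H}(h_x)\approx0$ whenever $\operatorname{dist}(x,\Lambda_L^c)>2\beta$. With (3), this proves:

**(D)** *For the standard sample with $L\ge\beta^{11}$, replacing the depth $4\beta$ in (1) by any depth in $[2\beta,\beta^{10}]$ changes $I$ negligibly.*

## 4. Universality of the edge current

Fix an invertible $\omega$, two parents $h^1,h^2$ of it, and an integer $p\ge1$. Put
$$\ell=\lceil\beta^{3p+11}\rceil,\qquad\mathcal B=\{x:\ |x_1|\le10\ell,\ \beta<x_2\le12\beta\}.$$
Since $\ell$ is polynomial in $\beta$, negligible errors remain negligible when multiplied by powers of $\ell$.

An *edge Hamiltonian* is a finite sum $H=\sum_xH_x$, where $(H_x)$ is an interaction with fixed locality bounds, such that:

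- $H_x=0$ for $x_2\le0$;
- $H_x\ge0$ and $\omega(H_x)=0$ for $x\in\mathcal B$;
- for each ball of radius $\beta$ contained in $\mathcal B$, there is $i\in\{1,2\}$ with $H_x\ge h^i_x$ throughout that ball.

Write $\mathcal J(H)=\beta^2I(\beta,H)$.

**Proposition 4.** *Any two edge Hamiltonians satisfy $|\mathcal J(H)-\mathcal J(\tilde H)|\le C\beta^{-p}$.*

*Proof.* The terms $1_{x_1\le\ell}H_x+1_{x_1\ge-\ell}\tilde H_x$ define an edge Hamiltonian. It agrees with $H$ for $x_1<-\ell$ and with $\tilde H$ for $x_1>\ell$. By comparing both Hamiltonians with this one, we may assume that
$$H_x=\tilde H_x\quad\text{for }|x_1-a|\le2\ell,\qquad\text{where }a=4\ell\text{ or }a=-4\ell.\tag{4}$$

**Step 1: passing to the vacuum.** Let $\omega\otimes\omega'=\omega_0\circ\alpha$, and let $h'$ be a parent of $\omega'$. Put $q_x=\alpha(H_x)$. Put $q'_x=\alpha(h'_x)$ for $x\in\mathcal B$, and $q'_x=0$ otherwise. On a second copy of the doubled system, define $\tilde q_x,\tilde q'_x$ in the same way from $\tilde H$. On the combined system, set
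$$k_x=q_x+q'_x+\tilde q_x+\tilde q'_x,\qquad K=\beta\sum_xk_x,\qquad\varphi=\varphi_K .$$
Terms from different families among these four commute. Since $\alpha$ preserves the trace, $\varphi$ reproduces the Gibbs expectations of $H$ on the $q_x$, and those of $\tilde H$ on the $\tilde q_x$.

Let $n_z$ now count all modes at $z$. Call a state $\chi$ *cold* if $\chi(n_z)\approx0$ for $|z_1|\le9\ell$ and $3\beta<z_2\le11\beta$. By Lemmas 2 and 3, $\varphi$ is cold. Let
$$\mathcal C=\{x:\ |x_1|\le8\ell,\ 4\beta<x_2\le10\beta\}.$$
By Lemma 1 and (3), every cold state satisfies
$$\chi(k_x)\approx0,\qquad|\chi([q_x,X])|\le O(\beta^{-\infty})\|X\|\qquad(x\in\mathcal C).\tag{5}$$

**Step 2: current conservation.** Let $\mathcal R=\{x:1\le x_2\le4\beta\}$. Put $j_{xy}=\beta^2\,i[q_x,q_y]$ if $x,y\in\mathcal R$ and $|x-y|\le\beta$, and $j_{xy}=0$ otherwise. Let
$$J_m=\sum_{x_1\le m<y_1}j_{xy},$$
so that $\varphi(J_0)\approx\mathcal J(H)$. For $u:\mathbb Z\to[-1,1]$ supported in $[-6\ell,6\ell]$, define
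$$A=\beta\sum_{y\in\mathcal R}u(y_1)\,q_y,\qquad V=\sum_{x,y}u(y_1)\,j_{xy}=\sum_m\big(u(m+1)-u(m)\big)J_m .$$
The last equality uses $j_{xy}=-j_{yx}$.

The difference $i[K,A]-V$ consists of commutators $[q_x,q_y]$ with $|x-y|>\beta$ or with $x\in\mathcal C$. By (5),
$$\chi(V)\approx\chi(i[K,A])\qquad\text{for every cold }\chi.\tag{6}$$
Take $\chi=\varphi$, and let $u$ be the indicator of an interval. Since $\varphi([K,A])=0$, we get $\varphi(J_m)\approx\mathcal J(H)$ for all $|m|\le6\ell$. Likewise $\varphi(\tilde J_m)\approx\mathcal J(\tilde H)$, where $\tilde J_m$ is built from $\tilde q$.

From now on, take the compactly supported $u$ for which
$$V=\frac1\ell\sum_{a\le m<a+\ell}J_m\;-\;\frac1\ell\sum_{0\le m<\ell}J_m .$$
This $u$ is $\ell^{-1}$-Lipschitz.

**Step 3: a trial state.** Let $D=[a-\ell/2,\;a+3\ell/2]\times[-\beta,8\beta]$. Let $\sigma$ exchange the two copies inside $D$: it sends each annihilation operator of the first copy to its partner, and the partner to minus the original. This automorphism is implemented by an even unitary. So $\psi=\varphi\circ\sigma$ has the same entropy as $\varphi$. It is cold, because $\sigma(n_z)=n_z$.

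The first sum in $V$ is localized deep inside $D$, and the second far outside. By (4) and Step 2,
$$\psi(V)\approx\mathcal J(\tilde H)-\mathcal J(H).\tag{7}$$

We next estimate the energy of $\psi$. Sites at distance at least $\beta$ from $\partial D$ contribute negligibly to $\sigma(K)-K$. For those inside $D$, this is because $k_x$ is symmetric between the copies, by (4). Sites near the top of $D$ lie in $\mathcal C$, so they contribute negligibly to both $\psi(K)$ and $\varphi(K)$. There are no terms near the bottom of $D$. The remaining $O(\beta^2)$ sites, near the two vertical sides, contribute $O(\beta)$ each. Therefore
$$\psi(K)-\varphi(K)\le C\beta^3.\tag{8}$$
This bound does not grow with $\ell$.

**Step 4: the perturbed Gibbs state.** Write $V=\sum_xV_x$, where
$$V_x=\tfrac12\sum_y\big(u(y_1)-u(x_1)\big)j_{xy}=\frac{\beta^2}{\ell}\,v_x .$$
Here $v$ is an interaction with uniform locality bounds and $O(\beta\ell)$ nonzero terms. For $x_2>2\beta$, the term $v_x$ is a sum of commutators of null terms, so $\omega_0(v_x^2)=0$.

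Let $t=\pm\beta^{p+3}$ and $\chi=\varphi_{K-tV}$. Since $|t|\beta/\ell\le\beta^{-1}$, Lemmas 1 and 3 show that $\chi$ is cold. Stationarity of $\chi$ says that $\chi([K,X])=t\,\chi([V,X])$ for every $X$. Together with (6), this gives
$$\chi(V)\approx t\,\chi(i[V,A]),\qquad[V,A]=\beta\sum_x\sum_{y\in\mathcal R}u(y_1)\,[V_x,q_y].$$

Replace $u(y_1)$ by $u(x_1)$ in the double sum. The error has norm at most
$$C\cdot\beta\ell\cdot\beta\cdot\frac{\beta^2}{\ell}\cdot\frac1\ell=\frac{C\beta^4}{\ell}.$$
By (5), dropping the restriction $y\in\mathcal R$ then changes the expectation negligibly. Put $V'=\sum_xu(x_1)V_x$. It commutes with the three families other than $q$. Using stationarity a second time,
$$\chi([V,A])=\chi([V',K])+O(\beta^4/\ell)=t\,\chi([V',V])+O(\beta^4/\ell).$$
Finally, $\|[V',V]\|\le C\beta\ell\,(\beta^2/\ell)^2$. Hence
$$|\chi(V)|\le Ct^2\beta^5/\ell\le C\beta^{-p}.\tag{9}$$

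**Step 5: conclusion.** The variational principles for $K-tV$ and for $K$ give
$$\chi(K-tV)-S(\chi)\le\psi(K-tV)-S(\psi),\qquad\varphi(K)-S(\varphi)\le\chi(K)-S(\chi).$$
Add them and use $S(\psi)=S(\varphi)$:
$$t\,\psi(V)\le\psi(K)-\varphi(K)+t\,\chi(V).$$
Using (8), (9) and both signs of $t$, we get $|\psi(V)|\le C\beta^{-p}$. By (7) this is the claim. ∎

**Proof of Theorem A, except part 4.** Fix a parent $h$, let $H_L$ be its standard sample, and put
$$e(\beta)=\limsup_{L\to\infty}\beta^2I(\beta,H_L).$$
For large $\beta$, every sample with $L\ge\beta^{3p+12}$, built from any parent, is an edge Hamiltonian. By Proposition 4, its value of $\beta^2I$ is $e(\beta)+O(\beta^{-p})$.

Let $\beta\le\beta'\le2\beta$. For large $L$, the operator $(\beta'/\beta)H_L$ is an edge Hamiltonian at inverse temperature $\beta$. Its value of $\mathcal J$ equals $\beta'^2I(\beta',H_L)$, except that the depth is $4\beta$ instead of $4\beta'$. By (D) and Proposition 4,
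$$|e(\beta')-e(\beta)|\le C_p\beta^{-p}.$$
Summing over dyadic scales shows that $e(\beta)=e(\infty)+O(\beta^{-p})$ for every $p$. Define $c(\omega)=12\,e(\infty)/\pi$. This proves the main estimate for large $\beta$. For bounded $\beta$ it holds because $I$ is bounded uniformly in $L$.

We may now compute $c$ with any parent. For part 1, use $h$ and $\alpha^{-1}(h)$; their standard samples have identical currents because $\operatorname{tr}\circ\,\alpha=\operatorname{tr}$. For part 2, use Lemma 2(c); the Gibbs state factorizes and the currents add. In part 3, every commutator in (1) vanishes. ∎

## 5. The value on free fermions

We use the parent of Lemma 2(d). Its term $h_x$ is the second quantization of $P1_xP$ on $\operatorname{Ran}P$. Put
$$X=P1_{x_1\le0}P,\qquad Y=P1_{x_2>0}P,\qquad Z=P1_{x_1\le0,\;x_2>0}P .$$
Functions of $Y$ are taken on $\operatorname{Ran}P$ and extended by zero. The following identity is a case of the generalized real-space Chern formula of [FZG]. We include a proof.

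**Lemma 5.** *The commutator $[Z,Y]$ is trace class, and for every continuous $g$,*
$$\operatorname{Tr}\big(g(Y)\,i[Z,Y]\big)=\frac{\nu}{2\pi}\int_0^1E\,g(E)\,dE .$$

*Proof.* We have
$$Z-XY=\big(P1_{x_1\le0}(1-P)\big)\big((1-P)1_{x_2>0}P\big).$$
Both kernels decay rapidly off the diagonal. The first also decays away from the vertical axis, and the second away from the horizontal axis. So the product has kernel at most $F(|x|+|y|)$ and is trace class. Taking adjoints shows that $[X,Y]$ is trace class, and hence so is $[Z,Y]=[Z-XY,Y]+[X,Y]Y$. By cyclicity,
$$\operatorname{Tr}\big(g(Y)[Z,Y]\big)=\operatorname{Tr}\big(Yg(Y)[X,Y]\big).$$

For a polynomial $r$, cyclicity also gives $\operatorname{Tr}(r'(Y)[X,Y])=\operatorname{Tr}[X,r(Y)]$. Write
$$r(Y)=r(0)P+(r(1)-r(0))Y+W,$$
where $W$ is a polynomial multiple of $Y-Y^2$. The kernel of $W$ decays away from the horizontal axis. So $[1_{x_1\le0},W]$ is trace class, and its diagonal vanishes. Its compression to $\operatorname{Ran}(1-P)$ is zero, and its compression to $\operatorname{Ran}P$ is $[X,W]$. Thus $\operatorname{Tr}[X,W]=0$, and
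$$\operatorname{Tr}\big(r'(Y)\,i[X,Y]\big)=\frac\nu{2\pi}\int_0^1r'(E)\,dE .$$
Uniform approximation of $E\,g(E)$ by polynomials finishes the proof. ∎

**Proof of Theorem A, part 4.** By (D) we may use depth $\beta^{10}$ in (1). Let $f(E)=(1+e^E)^{-1}$. As $L\to\infty$, the operators $P1_{\Lambda_L}P$ converge strongly to $Y$. So the current converges to
$$\sum_{\substack{x_1\le0<y_1\\ 1\le x_2,\,y_2\le\beta^{10}}}\operatorname{Tr}\big(f(\beta Y)\,i[P1_xP,P1_yP]\big).$$
Replacing $f(\beta E)$ by $g(E)=f(\beta E)-f(\beta)$ changes this sum negligibly.

We now remove the depth cutoff. Write $g(E)=(1-E)g_1(E)$ on $[0,1]$, with $g_1$ compactly supported and $\|g_1\|_{C^4}\le C\beta^5$. Let $\hat x_2$ be the position operator. Duhamel's formula gives $\|[\hat x_2,[\hat x_2,e^{itY}]]\|\le C(1+t^2)$. By Fourier inversion, $\|[\hat x_2,[\hat x_2,g_1(Y)]]\|\le C\beta^5$. Since $g(Y)=P1_{x_2\le0}\,g_1(Y)$, it follows that
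$$\|g(Y)1_z\|\le C\beta^5z_2^{-2}\qquad(z_2\ge1).$$
The $(x,y)$ term of the sum is therefore at most $\beta^5\max(x_2,y_2)^{-2}F(|x-y|)$. So removing the cutoff costs $O(\beta^{-5})$, and the resulting absolutely convergent sum equals $\operatorname{Tr}(g(Y)\,i[Z,Y])$. By Lemma 5,
$$\frac\pi{12}\,c(\omega_P)=\lim_{\beta\to\infty}\frac{\nu\beta^2}{2\pi}\int_0^1E\,\big(f(\beta E)-f(\beta)\big)\,dE=\frac\nu{2\pi}\int_0^\infty\frac{E\,dE}{1+e^E}=\frac{\pi\nu}{24}.$$
Thus $c(\omega_P)=\nu/2$. ∎

## 6. The $\mathbb Z_2$ indices

In class AII we use the usual notation. There $P$ is a $T$-invariant Fermi projection on $\ell^2(\mathbb Z^d;\mathbb C^n)$ with rapidly decaying kernel, and $\omega_P(a^*(g)a(f))=\langle f,Pg\rangle$. In class DIII, $Tf=R\bar f$, where $R$ is on-site, real and orthogonal, with $R^2=-1$.

Call $P$ *trivial* if $\omega_P=\omega_*\circ\alpha$ for a symmetric pure product state $\omega_*$ and a symmetric, possibly interacting, LGA $\alpha$.

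### 6.1 Preliminaries

**Lemma 6.** *An index of free states that is additive under $\oplus$ and vanishes on trivial $P$ is invariant under stable equivalence.*

*Proof.* We first make the ancillas free. On one site, a symmetric pure state is a vector $v$ of definite parity (in class AII, definite charge) fixed by the antiunitary that implements $\tau$. The square of this antiunitary is proportional to parity. So all such vectors have the same parity, and in class AII their charge is even.

There is a free vector $v'$ of the same kind, with the same charge in class AII. In that class, fill Kramers pairs. In class DIII, $\tau$ multiplies the on-site parity by $(-1)^n$, so $n$ is even, and any orthogonal complex structure anticommuting with $R$ defines such a $v'$. The real rotation from $v$ to $v'$ is generated by a symmetric on-site term.

Next, every $P'$ has a partner $P''$ with $P'\oplus P''$ trivial. Take $P''=1-P'$ and use the rotation in Lemma 2(d). In class DIII, give the second copy the matrix $-R$. In class AII, use $(2P'-1)\otimes\sigma_3$ and $1\otimes\sigma_1$ in place of $J_1$ and $J_0$. In both cases the rotation commutes with the symmetries.

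If $P$ and $P'$ are stably equivalent, then $P\oplus P''$ becomes trivial after adding free on-site ancillas. So the indices of $P$ and $P'$ both equal minus the index of $P''$. ∎

**Lemma 7.** *Let $(b_k)$ be a complete system of fermionic modes. A pure state $\psi$ with $\sum_k\psi(b_k^*b_k)<\infty$ is a vector state in their Fock representation.*

*Proof.* In the GNS representation, $\prod_{k>M}(1-b_k^*b_k)\ne0$ for large $M$. Applying some of $b_1,\dots,b_M$ to a vector in its range produces a nonzero vector annihilated by all $b_k$. The representation is irreducible, so it is the Fock representation. ∎

**Twisting a disentangler.** Let $s(x,y)=\overline{s(y,x)}$ be phases with $s(x,x)=1$; in class DIII they are signs. Define the flux $\vartheta\in(-\pi,\pi]$ and the twist of a one-particle operator $O$ by
$$e^{i\vartheta(x,y,z)}=s(x,y)s(y,z)s(z,x),\qquad O^\sharp_{xy}=s(x,y)\,O_{xy}.$$
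Let $U_x$ be multiplication by $s(\cdot,x)$, and let $\theta_x$ be the corresponding on-site automorphism $a_y^*\mapsto s(y,x)a_y^*$.

Suppose $P$ is trivial, with $\alpha=\alpha_1$ generated by $G_y(t)$. Let $\alpha_t^\sharp$ be generated by the interaction $\theta_y(G_y(t))$. Put
$$\omega_t=\omega_*\circ\alpha_t,\qquad\psi_t=\omega_*\circ\alpha^\sharp_t,\qquad\psi=\psi_1 .$$
The state $\psi$ is pure and even, and its two-point function decays rapidly.

The state $\omega_*$ is $\theta_x$-invariant, so $\psi_t\circ\theta_x$ is generated from it by the terms $\theta_x^{-1}\theta_y(G_y)$. A constant phase acts trivially on $G_y$. So this term is $G_y$ with each $a_z^*$ multiplied by $e^{i\vartheta(x,z,y)}$.

Fix $\rho\ge1$, and let $\hat G_y$ be the tracial conditional expectation of $G_y$ onto $\mathcal A_{B_{3\rho}(x)}$. For real $m$, let $\psi^{(m)}_t$ be the evolution of $\omega_*$ under
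$$G^{(m)}=\sum_{y\in B_{2\rho}(x)}e^{imM_y}\,\hat G_y\,e^{-imM_y},\qquad M_y=\sum_{z\in B_{3\rho}(x)}\vartheta(x,z,y)\,n_z .$$
Lieb–Robinson bounds and Duhamel's formula give, in norm on $\mathcal A_{B_\rho(x)}$ and uniformly for $t\in[0,1]$,
$$\psi_t\circ\theta_x=\psi^{(1)}_t+O(\rho^{-\infty}),\qquad\omega_t=\psi_t^{(0)}+O(\rho^{-\infty}).\tag{10}$$

### 6.2 Class DIII in two dimensions

Place a $\pi$-flux at $o=(\frac12,\frac12)$. That is, put $s(x,y)=-1$ if $|\arg(x-o)-\arg(y-o)|>\pi$, and $s(x,y)=1$ otherwise. For large $|x|$ and $\rho=|x|/100$, the flux $\vartheta$ vanishes on $B_{3\rho}(x)$. Hence $(P^\sharp)^2-P^\sharp$ has kernel at most $F(|x|+|y|)$ and is trace class.

The space of zero modes $\mathcal K=\ker(P^\sharp-\frac12)$ is therefore finite dimensional. It is invariant under conjugation and under $R$, so $\dim\mathcal K=2k$. The DIII index is $k\bmod2$, the parity of the number of Majorana Kramers pairs bound to the flux [QHRZ, DS].

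**Proof of Theorem B(1).** By Lemma 6, it suffices to show that $k$ is even when $P$ is trivial.

Let $Q_0$ project onto the $+i$ eigenspace of $R$ in $\mathcal K$, and put $Q=1_{(1/2,\infty)}(P^\sharp)+Q_0$. Then $\bar Q=1-Q$, and $Q-P^\sharp$ is trace class. Define $\Gamma$ by $\psi(\Phi(f)^*\Phi(g))=\langle f,\Gamma g\rangle$. By (10) with $\vartheta=0$, the kernel of $\Gamma-P^\sharp$ is at most $F(|x|+|y|)$. So $\operatorname{Tr}Q(1-\Gamma)Q<\infty$. By Lemma 7, $\psi$ is given by a vector $\Psi$ in the Fock space of $Q$.

The state $\psi$ is even. It is also $\tau$-invariant, because $s$ is real. So $\Psi$ is an eigenvector of the parity operator $\Theta$, and $\tau$ is implemented by an antiunitary $\mathcal T$ fixing $\Psi$. Irreducibility gives $\mathcal T\Theta\mathcal T^{-1}=\pm\Theta$, and evaluating on $\Psi$ shows that the sign is $+$.

On the other hand, $TQT^{-1}=Q-Q_0+\bar Q_0$. So $\mathcal T$ maps the vacuum of $Q$ to the vector in which the $k$ zero modes are filled. Since $\mathcal T$ preserves parity, $k$ is even. ∎

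**Proof of Corollary C.** In classes D, A and C the invariant is a fixed nonzero multiple of $\nu$, so Theorem A applies. Class DIII is Theorem B(1). In class AII, [BBR] shows that the Fu–Kane–Mele index vanishes on trivial $P$ (taken exponentially local, as there), and Lemma 6 applies. ∎

### 6.3 Class AII in three dimensions

We prove a lattice form of the Witten effect [W, RF]. Let $\hat x$ be the unit vector from $(\frac12,\frac12,\frac12)$ towards $x$. Choose unit spinors $u_x\in\mathbb C^2$ with $(\hat x\cdot\sigma)u_x=u_x$. Let $s(x,y)$ be the phase of $\langle u_x,u_y\rangle$, or $1$ if this overlap vanishes. This describes a unit monopole.

Write $\operatorname{Tr}_xO=\operatorname{Tr}(1_xO)$. The charge bound to the monopole is
$$\mu(P)=\mathcal Q(P^\sharp)\bmod\mathbb Z,\qquad\text{where}\quad\mathcal Q(\Gamma)=\sum_x\operatorname{Tr}_x\big(1_{(1/2,\infty)}(\Gamma)-P\big).\tag{11}$$
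Convergence is part of Lemma 8 below. Clearly $\mu$ is additive.

For large $r=|x|$, put $\rho=r^{1/100}$. The number $|\vartheta|$ is half the area of a spherical triangle, so $|\vartheta|\le C\rho^2r^{-2}$ on $B_{3\rho}(x)$.

Call a self-adjoint $\Gamma$ with rapidly decaying kernel a *deformation* of $P$ if, for all large $|x|$, its compression to $\ell^2(B_\rho(x))$ satisfies
$$U_x^*\Gamma U_x=P+\Delta_x+O(r^{-7/2}),\qquad\|\Delta_x\|\le Cr^{-7/4},\qquad T\Delta_xT^{-1}=-\Delta_x .$$
Deformations form a convex set. It contains $P^\sharp$, since $U_x^*P^\sharp U_x$ has kernel $e^{i\vartheta(x,y,z)}P_{yz}$.

Let $W$ be a product of boundedly many factors, each either a deformation or the indicator function of a set of sites. Let $W_0$ be obtained by replacing every deformation by $P$. Then, uniformly in the sets,
$$\operatorname{Re}\operatorname{Tr}_x(W-W_0)=O(r^{-7/2}).\tag{12}$$
To see this, compress all factors to $B_\rho(x)$, at cost $O(\rho^{-\infty})$, conjugate by $U_x$, and expand. The terms linear in the $\Delta_x$ are odd under $T$, so their $\operatorname{Tr}_x$ is imaginary. The remaining terms are $O(r^{-7/2})$. Note that $r^{-7/2}$ is summable over $\mathbb Z^3$.

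**Lemma 8.** *For every deformation $\Gamma$, the sum $\mathcal Q(\Gamma)$ converges absolutely, and its class modulo $\mathbb Z$ does not depend on $\Gamma$.*

*Proof.* We have $\|(\Gamma-\Gamma^2)1_x\|=O(r^{-7/4})$, so $\Gamma-\Gamma^2$ is Hilbert–Schmidt. For the same reason, so is the difference of two deformations.

Let $w(E)=3E^2-2E^3$. On bounded sets, $|1_{(1/2,\infty)}(E)-w(E)|\le C(E-E^2)^2$. So $1_{(1/2,\infty)}(\Gamma)-w(\Gamma)$ is trace class. Together with (12), this proves convergence and gives
$$e^{2\pi i\mathcal Q(\Gamma)}=\det\big(e^{-2\pi i\,w(\Gamma)}\big)\,\exp\Big(2\pi i\sum_x\operatorname{Tr}_x\big(w(\Gamma)-P\big)\Big).$$

Differentiate along a line segment of deformations with direction $\delta$. The function $e^{-2\pi iw(E)}-1$ is $(E-E^2)^2$ times an entire function. So the determinant is differentiable, and by cyclicity its logarithmic derivative is
$$-2\pi i\operatorname{Tr}\big(w'(\Gamma)\delta\big)=-6\pi i\operatorname{Tr}\{\Gamma-\Gamma^2,\delta\}.$$
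The derivative of $w(\Gamma)$ is $3\{\Gamma-\Gamma^2,\delta\}+[\Gamma,[\Gamma,\delta]]$, and (12) permits termwise differentiation of the sum. Hence the logarithmic derivative of $e^{2\pi i\mathcal Q}$ is $2\pi i$ times
$$\sum_x\operatorname{Tr}_x[\Gamma,[\Gamma,\delta]]=\lim_{L\to\infty}\operatorname{Tr}\big(1_{B_L}[\Gamma,[\Gamma,\delta]]\big)=\lim_{L\to\infty}\sum_x\operatorname{Re}\operatorname{Tr}_x\big([1_{B_L},\Gamma][\Gamma,\delta]\big),$$
where $B_L=B_L(0)$. Since $\delta$ is a difference of deformations, (12) bounds the last summands by $Cr^{-7/2}$, uniformly in $L$. Each tends to zero as $L\to\infty$. By dominated convergence the derivative vanishes. ∎

**Lemma 9.** *If $P$ is trivial, then $\mu(P)=0$.*

*Proof.* In (10), the first two $m$-derivatives of $G^{(m)}$ have norms $O(\rho^8r^{-2})$ and $O(\rho^{13}r^{-4})$. So those of $\psi_t^{(m)}$ have norms $O(\rho^8r^{-2})$ and $O(\rho^{16}r^{-4})$. Also $\tau(G^{(m)})=-G^{(-m)}$, which gives $\psi_t^{(m)}(\tau A)=\overline{\psi_t^{(-m)}(A)}$. Taylor expansion at $m=0$ therefore yields, on $\mathcal A_{B_\rho(x)}$,
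$$\psi_t\circ\theta_x=\omega_t+\lambda+O(r^{-7/2}),\qquad\|\lambda\|\le Cr^{-7/4},\qquad\lambda(\tau A)=-\overline{\lambda(A)}.\tag{13}$$
The functional $\lambda$ is Hermitian, so it vanishes on self-adjoint $\tau$-invariant operators.

By (13), the one-particle density matrix $\Gamma$ of $\psi$ is a deformation of $P$. By Lemma 8, it suffices to show that $\mathcal Q(\Gamma)\in\mathbb Z$.

The operator $\Gamma-\Gamma^2$ is positive and has summable diagonal by (12), so it is trace class. Hence $\Gamma-Q$ is trace class, where $Q=1_{(1/2,\infty)}(\Gamma)$. By Lemma 7, $\psi$ is a vector state in the particle–hole Fock space of $Q$. Since $\psi$ is $U(1)$-invariant, this vector is an eigenvector of the number of particles minus the number of holes. The eigenvalue is $\operatorname{Tr}(\Gamma-Q)$, which is thus an integer.

Put $N_L=\sum_{x\in B_L}n_x$ and $C_y=i[G_y(t),N_L]$. Modulo $\mathbb Z$ we now have
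$$\mathcal Q(\Gamma)\equiv\lim_{L\to\infty}(\psi-\omega_P)(N_L)=\lim_{L\to\infty}\int_0^1dt\sum_y(\psi_t\circ\theta_y-\omega_t)(C_y).$$
The family $(C_y)$ is local uniformly in $L$, self-adjoint and $\tau$-invariant. By (13) the summands are $O(|y|^{-7/2})$. For fixed $y$, we have $C_y\to0$ as $L\to\infty$, because $G_y$ conserves charge. So the limit is zero. ∎

**Proof of Theorem B(2).** Invariance of $\mu$ follows from Lemmas 6 and 9. It remains to evaluate $\mu$ on translation-invariant states.

Let $P$ be the negative spectral projection of the standard strong topological insulator
$$H(k)=\sum_{j=1}^3\sin k_j\;\sigma_j\otimes\sigma_1+\Big(2-\sum_{j=1}^3\cos k_j\Big)\,1\otimes\sigma_3,\qquad Tf=(i\sigma_2\otimes1)\bar f .$$
The on-site matrix $1\otimes\sigma_2$ conjugates $P$ to $1-P$ and $P^\sharp$ to $1-P^\sharp$. Therefore
$$\mathcal Q(P^\sharp)=-\tfrac12\dim\ker\big(P^\sharp-\tfrac12\big).$$
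In an eigenbasis of $1\otimes\sigma_2$, the operator $1-2P$ is off-diagonal. Its block is a unitary $U(k)$ of three-dimensional winding number $\pm1$. The dimension above is congruent modulo 2 to the Fredholm index of $U^\sharp$.

Up to a compact operator, $U^\sharp$ has kernel $\langle u_x,u_y\rangle U_{xy}$. This is the compression of $U\otimes1$ to the range of $(1+\hat x\cdot\sigma)/2$. By the index theorem of Prodan and Schulz-Baldes [PS], the index of this compression is the winding number, up to sign. Hence $\mu(P)=\frac12$.

Shifting $k$ by $\pi e_j$ conjugates $P$ by the signs $(-1)^{x_j}$, and so does not change $\mu$. We obtain four models with $\mu=\frac12$, whose Fu–Kane–Mele indices are $(1;000)$, $(1;100)$, $(1;010)$ and $(1;001)$. These generate $\mathbb Z_2^4$.

Translation-invariant AII projections are classified, up to adding on-site projections and smooth symmetric homotopy, by the additive indices $(\nu_0;\nu_1\nu_2\nu_3)\in\mathbb Z_2^4$ [FKM, Ki09, DG]. Such a homotopy gives an LGA through its Kato generator [BBR, App. B]. That generator is odd under $T$, so the LGA is symmetric. Thus $\mu$ and $\nu_0/2$ are homomorphisms on $\mathbb Z_2^4$ that agree on generators, and they are equal. ∎
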